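\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dw}{\,\mathrm{d}w}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\title[A refinement of Beckner's inequality]{On a Sharp First Order Refinement of Beckner's Inequality on $\mathbb{S}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\ge2$, Beckner's inequality on $\Sn$ splits into two sharp conformally invariant inequalities,
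$$\frac1n\ln\int_{\Sn}e^{nu}\le\E(u)\le\int_{\Sn}u+\frac{1}{2(n-1)!}\int_{\Sn}uP_nu .$$
Here $\E$ is the limit of the normalized Toeplitz determinants on spherical polynomials. It is finite for all continuous $u$, and its Hessian at $0$ has order one, whereas $P_n$ has order $n$. The first inequality follows from a sharp lower bound for the Toeplitz determinant of each degree, for which we find all cases of equality. The main tools are a variance bound for orthogonal polynomials with an arbitrary weight, proved by a Clifford algebra argument, and a pointwise estimate of the Bergman kernel along great circles.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $n\ge2$ and let $\mathrm{d}w$ be the rotation invariant probability measure on $\Sn$. Integrals are over $\Sn$ unless another domain is shown. Beckner's inequality \cite{Beckner} (see also \cite{CL}, and \cite{Onofri} for $n=2$) states that
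\begin{equation}\label{beckner}
\frac1n\ln\int e^{nu}\dw\le\B(u):=\int u\dw+\frac{1}{2(n-1)!}\int uP_nu\dw .
\end{equation}
The Paneitz operator $P_n$ acts on the space $\mathcal H_k$ of spherical harmonics of degree $k$ as multiplication by $n!\,\lambda_k$, where $\lambda_k=\binom{n+k-1}{n}$. Both sides of \eqref{beckner} are conformally invariant.

The Chang--Yang conjecture \cite{CY87,CY95} asserts that the quadratic term in \eqref{beckner} can be halved when $e^{nu}$ has its center of mass at the origin. On $\mathbb S^2$ it was proved by Gui and Wei \cite{GW} under axial symmetry and by Gui and Moradifam \cite{GM} in general. Li, Wei and Ye \cite{LWY} settled the axially symmetric case on $\mathbb S^4$. Recently Gui, Li, Wei and Ye \cite{GLWY} proved the conjecture for all $n\ge3$, and the corresponding rigidity theorem was obtained in \cite{GHLWXY}. These results keep the energy $\int uP_nu$ and lower its coefficient under a constraint.

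On the circle, all such inequalities have a common source in Toeplitz determinants. By Szeg\H{o}'s limit theorem, the normalized determinants of $e^u$ increase to a limit given by the $H^{1/2}$ energy of $u$. Comparing the first determinant with the limit gives the Lebedev--Milin inequality, which is \eqref{beckner} for $n=1$. The later determinants give the improvements under moment conditions \cite{Widom}. Chang and Hang \cite{CH} and Chang and Gui \cite{CG} began the search for a counterpart of this picture on $\mathbb S^2$.

In this paper, we compare the first Toeplitz determinant on $\Sn$ with all the others and with their limit. Let $V_m=\mathcal H_0\oplus\dots\oplus\mathcal H_m$ be the space of real polynomials of degree at most $m$ on $\Sn$. Its dimension is
$$D_m=\frac{n+2m}{n}\binom{n+m-1}{m}.$$
Fix an orthonormal basis $s_1,\dots,s_{D_m}$ of $V_m$ and put $G_m(f)=\big(\int s_is_jf\dw\big)_{i,j}$. For $u\in C(\Sn)$ define
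\begin{equation}\label{Lm}
L_m(u):=\frac{\ln\det G_m(e^{(n+2m)u})}{(n+2m)D_m},\qquad \E(u):=\lim_{m\to\infty}L_m(u).
\end{equation}
The exponent $n+2m$ makes $L_m$ conformally invariant, and $L_0(u)$ is the left side of \eqref{beckner}. The limit exists by a theorem of Berman and Boucksom \cite{BB}. It is the Monge--Amp\`ere energy at equilibrium of the real sphere in the complex quadric (see Remark \ref{rem:BB}).

Our main theorem places this limit between the two sides of Beckner's inequality.

\begin{theorem}\label{main}
Let $n\ge2$. Then
\begin{align}
\frac1n\ln\int e^{nu}\dw&\le\E(u)&&\text{for all }u\in C(\Sn),\label{first}\\
\E(u)&\le\B(u)&&\text{for all }u\in C(\Sn)\cap H^{n/2}(\Sn).\label{second}
\end{align}
Both are equalities when $u=-\ln(a_0+a\cdot x)$ with $|a|<a_0$.
\end{theorem}

Inequality \eqref{first} is the limit of a sharp inequality in each degree.

\begin{theorem}\label{det}
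Let $n\ge2$ and $m\ge1$. For every nonnegative $f\in L^1(\Sn)$ which is not zero a.e.,
\begin{equation}\label{detineq}
\big(\det G_m(f)\big)^{1/D_m}\ge\Big(\int f^{\frac{n}{n+2m}}\dw\Big)^{\frac{n+2m}{n}}.
\end{equation}
Equality holds if and only if $f=(a_0+a\cdot x)^{-n-2m}$ a.e.\ with $|a|<a_0$.
\end{theorem}

Thus, among conformal metrics $e^{2u}g_{\Sn}$ of given volume, each determinant $L_m$ is minimized exactly by the round metrics. The classical lower bound for the left side of \eqref{detineq} is the smaller quantity $\exp\int\ln f\dw$.

The energy $\E$ is much smaller than $\B$. It satisfies $\E(u)\le\max u$, and it is governed by a first order operator. For $x\in\Sn$ and a unit vector $v\perp x$, let
$$\Lambda_vu(x):=\big|\partial_\theta\big|\,u(x\cos\theta+v\sin\theta)\Big|_{\theta=0},\qquad\text{where }|\partial_\theta|e^{ij\theta}=|j|e^{ij\theta}.$$
Let $\Lambda u(x)$ be the average of $\Lambda_vu(x)$ over $v$. Then $\int u\Lambda u\dw$ is the Lebedev--Milin energy $\sum_j|j||\hat u(j)|^2$, averaged over all great circles.

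\begin{corollary}\label{cor}
Let $u$ be real analytic on $\Sn$. Then
\begin{equation}\label{expansion}
\E(\varepsilon u)=\varepsilon\int u\dw+\frac{n\varepsilon^2}{2}\int u\Lambda u\dw+O(\varepsilon^3)\qquad(\varepsilon\to0),
\end{equation}
and for every $c\in\R$,
\begin{equation}\label{explicit}
\frac1n\ln\int e^{nu}\dw\le c+\int(u-c)_+\Big(\int_0^1(1+t\Lambda u)_+^n\dd t\Big)\dw .
\end{equation}
\end{corollary}

The eigenvalue of $\Lambda$ on $\mathcal H_k$ is at most $k$, and equals $1$ for $k=1$. In the expansion of $\B$ it is replaced by $\lambda_k\ge k^n/n!$, and $\lambda_k>k$ for $k\ge2$. So \eqref{first} is strictly stronger than the inequalities of Onofri and Beckner. At second order it gains a factor of order at least $k^{n-1}$ on the $k$-th mode, with no constraint on $u$. We do not classify the cases of equality in Theorem \ref{main}. Nor does Theorem \ref{main} contain the constrained inequality of \cite{GLWY}: the two results improve \eqref{beckner} in different directions.

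The closest earlier results that we know come from complex geometry. The analogue of \eqref{first} with integration over a whole K\"ahler--Einstein Fano manifold is the Ding--Tian inequality \cite{DT}; see \cite{BBGZ} for its finite dimensional version. Moser--Trudinger inequalities for singular measures, without sharp constants, are studied in \cite{DMV}. Berman \cite{Berman10} proved sharp upper bounds for Gram determinants of holomorphic sections on $\mathbb S^2$. In \eqref{first} and \eqref{detineq} the integrals are over the real points of the quadric, and the convexity used in the complex case is not available.

To prove Theorem \ref{det}, we test the second variation at a minimizer with balanced coordinate functions. This idea goes back to Hersch \cite{Hersch} and Frank and Lieb \cite{FL}, and it is also used in \cite{GLWY}. The new input is Theorem \ref{variance}, a sharp variance bound which holds for every weight. Its proof is modelled on the CMV structure of orthogonal polynomials on the circle \cite{CMV}. Bony's maximum principle \cite{Bony} then identifies the minimizers. Complex convexity \cite{Berndtsson} is needed only to show that a minimizer exists. To prove \eqref{second}, we bound the equilibrium density pointwise by $(1+\Lambda u)^n$. We combine this with a Kazdan--Warner identity and a monotonicity argument in the spirit of Struwe \cite{Struwe}.

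Section 2 contains the basic properties of $L_m$ and $\E$. In Section 3 we prove the two estimates on the Bergman kernel. Theorem \ref{det} is proved in Section 4, and Theorem \ref{main} and Corollary \ref{cor} in Section 5. The existence of a minimizer (Lemma \ref{exist}) and a volume comparison needed for it (Lemma \ref{sublevel}) are left to the appendices.

\section{Preliminaries and some basic estimates}

An element $T$ of $\Gamma=SO_0(1,n+1)$ defines a M\"obius map $\tau$ of $\Sn$ by
$$T(1,x)=j_T(x)\,(1,\tau x).$$
The functions $j_T$ are exactly the functions $a_0+a\cdot x$ with $a_0=\sqrt{1+|a|^2}$. The Jacobian of $\tau$ is $j_T^{-n}$, and
\begin{equation}\label{chord}
1-\tau x\cdot\tau y=\frac{1-x\cdot y}{j_T(x)j_T(y)} .
\end{equation}
Put $u_T=u\circ\tau-\ln j_T$. The elements of $V_m$ are the restrictions to $\{(1,x)\}$ of the forms of degree $m$ on the light cone. Hence $p\mapsto j_T^m\,p\circ\tau$ is a linear action of $\Gamma$ on $V_m$. It has determinant one, since $\Gamma$ is connected and semisimple. A change of variables now gives
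\begin{equation}\label{inv}
L_m(u_T)=L_m(u),\qquad\E(u_T)=\E(u).
\end{equation}

We recall the balancing lemma (\cite{Hersch,DE}). Let $\mu$ be a probability measure with a smooth positive density. Then there is a unique boost $T$ (a positive symmetric element of $\Gamma$) with $\int\tau x\dd\mu(x)=0$. Indeed, $j_T$ is the unique critical point of $j\mapsto\int\ln j\dd\mu$, a proper function with positive definite Hessian on hyperbolic space. In particular $T$ depends smoothly on $\mu$ in smooth families. We call $T$ the \emph{frame} of $\mu$.

By the formula
$$\det G_m(f)=\frac1{D_m!}\int_{(\Sn)^{D_m}}\big(\det s_i(x_j)\big)^2\prod_jf(x_j)\dw(x_j),$$
the functionals $L_m$ and $\E$ are convex and nondecreasing. They vanish at $0$ and commute with the addition of constants, so they are $1$-Lipschitz for the sup norm. Jensen's inequality gives $L_m(u)\ge\int u\dw$. Define the Bergman density
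\begin{equation}\label{bergman}
b_m^u(x):=\frac{e^{(n+2m)u(x)}}{D_m}\max_{p\in V_m\setminus\{0\}}\frac{p(x)^2}{\int p^2e^{(n+2m)u}\dw}.
\end{equation}
It is a probability density, and
\begin{equation}\label{dL}
\frac{\mathrm{d}}{\mathrm{d}t}L_m(u+th)=\int h\,b_m^{u+th}\dw .
\end{equation}

For a probability measure $\mu$ let $\E^*(\mu)=\sup_u\big(\int u\dd\mu-\E(u)\big)$. This functional is convex, weakly lower semicontinuous and nonnegative, and $\E^*(\mathrm{d}w)=0$. By Fenchel duality,
\begin{equation}\label{fenchel}
\E(u)=\max_\mu\Big(\int u\dd\mu-\E^*(\mu)\Big).
\end{equation}
We write $\mu\in\partial\E(u)$ when $\mu$ attains this maximum. In that case $\E(u')\ge\E(u)+\int(u'-u)\dd\mu$ for all $u'$. Take $u'=u_T$ along the flow of $\nabla x_i$ and use \eqref{inv}. For smooth $u$ we obtain the Kazdan--Warner identity
\begin{equation}\label{KW}
\int(\nabla x_i\cdot\nabla u-x_i)\dd\mu=0,\qquad\mu\in\partial\E(u),\quad i=1,\dots,n+1.
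\end{equation}

Finally, for $k\ge1$ the kernel $-\ln(1-x\cdot y)$ acts on $\mathcal H_k$ with eigenvalue $1/(n\lambda_k)$; see \cite{Beckner} or \cite[Section 3]{GLWY}.

\section{Refined Estimates on the Bergman kernel}

The first estimate holds in every degree and does not depend on the weight. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{theorem}\label{variance}
Let $f$ be positive and continuous, and let $\Pi$ be the orthogonal projection of $L^2(f\dw)$ onto $V_m$. For every M\"obius map $\tau=(\tau_1,\dots,\tau_{n+1})$,
\begin{equation}\label{var}
\sum_{i=1}^{n+1}\|(1-\Pi)\tau_i\Pi\|_2^2\le\binom{n+m-1}{m}=\frac{nD_m}{n+2m}.
\end{equation}
\end{theorem}

\begin{proof}
The change of variables $y=\tau x$ preserves $V_m$ up to the factor $j_T^m$, which can be absorbed in the weight. So we may assume $\tau_i=x_i$.

First let $f=1$, and call the left side of \eqref{var} $a_m$. Multiplication by $x_i$ maps $\mathcal H_k$ into $\mathcal H_{k-1}\oplus\mathcal H_{k+1}$, and $\sum x_i^2=1$. Therefore
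\begin{equation}\label{rec}
a_m+a_{m-1}=\dim\mathcal H_m,\qquad a_{-1}=0 .
\end{equation}
It follows that $a_m=\binom{n+m-1}{m}$.

Now let $f$ be arbitrary. Choose Hermitian $d\times d$ matrices $c_1,\dots,c_{n+1}$ with $c_ic_j+c_jc_i=2\delta_{ij}$. Then $X=\sum x_ic_i$ is a unitary involution of $L^2(f\dw)\otimes\C^d$, and
$$\|(1-\Pi)X\Pi\|_2^2=d\sum_i\|(1-\Pi)x_i\Pi\|_2^2 .$$
Put $W_m=V_m\otimes\C^d$. The operator $(1-\Pi)X\Pi$ has norm at most one. Its rank is
$$r_m=\dim W_m-\dim(W_m\cap XW_m)=\dim(W_m+XW_m)-\dim W_m,$$
which does not depend on $f$. So the left side of \eqref{var} is at most $r_m/d$. In particular $r_k\ge da_k$ for all $k$.

The space $W_{m-1}+XW_{m-1}$ lies in $W_m$ and is invariant under $X$. Hence it lies in $W_m\cap XW_m$. By \eqref{rec},
$$r_m\le dD_m-(dD_{m-1}+r_{m-1})\le d(\dim\mathcal H_m-a_{m-1})=da_m .$$
This proves \eqref{var}.
\end{proof}

The second estimate is pointwise and asymptotic. The rescaling in its proof follows the method of \cite{Berman04}. For related results on real sets see \cite{BT,BO}.

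\begin{theorem}\label{density}
Let $u$ be real analytic. Then $b_m^u\le C$ for all $m$, and
\begin{equation}\label{dens}
\limsup_{m\to\infty}b_m^u(x)\le\big(1+\Lambda u(x)\big)_+^n .
\end{equation}
The constant $C$ is uniform on line segments of real analytic functions. Moreover, every $\mu\in\partial\E(u)$ satisfies $\mu\le(1+\Lambda u)_+^n\dw$.
\end{theorem}

\begin{proof}
Let $p\in V_m$ and $g=pe^{mu}$. Restrict all functions to a great circle, parametrized by $z=e^{i\theta}$, and let $U$ be the harmonic extension of $u$ to $|z|<1$. Since $z^mp$ is a polynomial in $z$, the maximum principle gives $|z^mp|e^{mU}\le\|g\|_\infty$ in the disk. For small $y>0$ we have
$$U(e^{-y}e^{i\theta})=u(\theta)-y|\partial_\theta|u(\theta)+O(y^2),\qquad\operatorname{Re}u(\theta+iy)=u(\theta)+O(y^2).$$
Since $g$ is real, we conclude that
\begin{equation}\label{growth}
|g(\theta+iy)|\le\|g\|_\infty\exp\Big(m|y|\big(1+|\partial_\theta|u(\theta)\big)+Cmy^2\Big),\qquad|y|\le y_0 .
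\end{equation}
The constants $C$ and $y_0$ do not depend on the circle, and they are uniform on segments of functions $u$. Cauchy's estimate gives $|\nabla g|\le Cm\|g\|_\infty$. Hence $|g|\ge\|g\|_\infty/2$ on a ball of radius $c/m$, and
\begin{equation}\label{nik}
\|g\|_\infty^2\le Cm^n\int g^2\dw .
\end{equation}
As $D_m\sim2m^n/n!$, this proves $b_m^u\le C$.

Fix $x$. Let $p_m$ attain the maximum in \eqref{bergman}, and normalize $g_m=p_me^{mu}$ by $\int g_m^2e^{nu}\dw=m^{-n}$. Then
$$g_m(x)^2e^{nu(x)}=m^{-n}D_mb_m^u(x).$$
The functions $\zeta\mapsto g_m(\exp_x(\zeta/m))$ are uniformly bounded and uniformly Lipschitz on $T_x\Sn=\R^n$. Pass to a subsequence which realizes the upper limit in \eqref{dens} and converges locally uniformly to a function $\phi$. By Fatou's lemma, $e^{nu(x)}\int_{\R^n}\phi^2\le|\Sn|$.

Put $\omega(v)=1+\Lambda_vu(x)$. Every line $t\mapsto\zeta+tv$ is a limit of rescaled great circles. By \eqref{growth} and Montel's theorem, $t\mapsto\phi(\zeta+tv)$ extends to an entire function bounded by $Ce^{\omega(v)|\operatorname{Im}t|}$. If $\omega(v)\le0$ for some $v$, then $\phi$ is constant on parallel lines, so $\phi=0$ and \eqref{dens} holds. Otherwise the Paley--Wiener theorem shows that $\hat\phi$ is supported in the convex body
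$$K=\{\eta\in\R^n:\ |\eta\cdot v|\le\omega(v)\text{ for all unit }v\}.$$
Urysohn's inequality bounds the volume of $K$ by that of the ball with the same mean width. So $|K|\le|B^n|(1+\Lambda u(x))^n$, and
$$e^{nu(x)}\phi(0)^2\le\frac{|K|}{(2\pi)^n}\,e^{nu(x)}\int_{\R^n}\phi^2\le\frac{|B^n||\Sn|}{(2\pi)^n}\big(1+\Lambda u(x)\big)^n .$$
Since $|B^n||\Sn|=2(2\pi)^n/n!$, this is \eqref{dens}.

Finally, let $\mu\in\partial\E(u)$ and let $h\ge0$ be a polynomial. For $t>0$, \eqref{dL}, \eqref{dens} and the bound on $b_m$ give
$$\int h\dd\mu\le\frac{\E(u+th)-\E(u)}{t}\le\frac1t\int_0^t\!\!\int h\,(1+\Lambda u+t'\Lambda h)_+^n\dw\dd t' .$$
Letting $t\to0$ finishes the proof.
\end{proof}

\begin{remark}\label{rem:BB}
The proof of \eqref{nik} does not involve $\E$. It shows that $\mathrm{d}w$ has the Bernstein--Markov property for analytic weights, and hence for all continuous weights. Thus \cite[Theorem A(ii)]{BB} applies and gives the existence of the limit in \eqref{Lm}, together with a formula for it. On $Q_0=\{z\in\C^{n+1}:\sum z_i^2=1\}$, let $\psi_u$ be the upper regularized envelope of the plurisubharmonic functions $\psi\le\ln^+|z|+O(1)$ with $\psi\le-u$ on $\Sn$. Then, with $dd^c=\frac i\pi\partial\bar\partial$,
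$$\E(u)=\frac1{2(n+1)}\sum_{j=0}^n\int_{Q_0}(\psi_0-\psi_u)\,(dd^c\psi_0)^j\wedge(dd^c\psi_u)^{n-j}.$$
We shall not use this formula.
\end{remark}

To apply Theorem \ref{density}, we need to estimate $\Lambda$ on logarithmic potentials.

\begin{lemma}\label{bathtub}
Let $\nu$ be a smooth probability density with $\nu\le M$ and $|\int y\,\nu\dw|\le\beta$. Then $\varphi(x)=-\int\ln(1-x\cdot y)\nu(y)\dw(y)$ satisfies
$$1+\Lambda\varphi\le(1+\beta)M^{1/n}.$$
\end{lemma}

\begin{proof}
Fix $x$ and put $t=x\cdot y$, $S=\sqrt{1-t^2}$ and $r^2=t^2+(v\cdot y)^2$. On the great circle through $x$ with direction $v$, the kernel is $-\ln(1-r\cos(\theta-\theta_0))$. Its Fourier series shows that
$$1+\Lambda_v\varphi(x)=\int\frac{\sqrt{1-r^2}}{1-t}\,\nu(y)\dw(y).$$
We may differentiate under the integral because the radial derivatives of the harmonic extensions of the kernel are $O(|x-y|^{-1})$, and $n\ge2$. The average of $\sqrt{1-r^2}$ over $v$ is $\kappa S$ with $\kappa=\kappa(n)$. Therefore
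$$1+\Lambda\varphi(x)=\kappa\int S^{-1}(1+t)\,\nu\dw .$$
Taking $\nu=1$ gives $\kappa\int S^{-1}\dw=1$.

The function $S$ has the same distribution under $(1+t)\dw$ as under $\mathrm{d}w$. Its distribution function is $P(\sigma)=c\int_0^\sigma r^{n-1}(1-r^2)^{-1/2}\dd r$. Since $P(\sigma)/\sigma^n$ increases, the inverse $\sigma(\cdot)$ of $P$ satisfies $\sigma(\lambda q)\ge\lambda^{1/n}\sigma(q)$ for $0<\lambda\le1$.

The measure $(1+t)\nu\dw$ is bounded by $M(1+t)\dw$. Its mass $b$ is at most $\min\{M,1+\beta\}$. By the bathtub principle,
$$1+\Lambda\varphi(x)\le\kappa M\int_0^{b/M}\frac{\mathrm{d}q}{\sigma(q)}=\kappa b\int_0^1\frac{\mathrm{d}q}{\sigma(qb/M)}\le b^{1-1/n}M^{1/n}.$$
The lemma follows.
\end{proof}

\section{proof of Theorem \ref{det}}

In this section we fix $m\ge1$ and write $D=D_m$, $\gamma=n/(2m)$ and $s=(s_1,\dots,s_D)^{\mathsf T}$. By rotation invariance, $|s|^2=D$ on $\Sn$. For a positive definite symmetric matrix $A$, put
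\begin{equation}\label{F}
p_A=\frac1D\langle As,s\rangle\in V_{2m},\qquad F(A)=-\frac1\gamma\ln\int p_A^{-\gamma}\dw-\frac1D\ln\det A .
\end{equation}
The function $F$ is invariant under scaling, and $F(I)=0$. It is also invariant under the action of $\Gamma$ on matrices induced by its action on $V_m$. This action replaces $p_A$ by $j_T^{2m}\,p_A\circ\tau$.

\begin{proposition}\label{Fpos}
We have $F\ge0$. If $F(A)=0$, then $p_A=c\,j_T^{2m}$ for some $c>0$ and $T\in\Gamma$.
\end{proposition}

Theorem \ref{det} follows at once. Take $A=G_m(f)^{-1}$, so that $\int p_Af\dw=1$. By H\"older's inequality,
$$\Big(\int f^{\frac n{n+2m}}\dw\Big)^{\frac{n+2m}n}\le\int p_Af\dw\,\Big(\int p_A^{-\gamma}\dw\Big)^{1/\gamma}=e^{-F(A)}\big(\det G_m(f)\big)^{1/D}.$$
Equality in \eqref{detineq} forces $F(A)=0$ and $f=c\,p_A^{-1-\gamma}$, so $f$ is a multiple of $j_T^{-n-2m}$. Conversely, these functions give equality by \eqref{inv}.

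The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{exist}
The function $F$ attains its infimum.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Fpos}]
Let $Z$ be the set of minimizers. Let $\mu_A$ be the probability measure proportional to $p_A^{-\gamma}\dw$, and let $T_A$ be its frame. We write $\tau^A$ for the corresponding M\"obius map and $\ell_A=j_{T_A}$.

\medskip\noindent\emph{Step 1: a differential inequality.}
Put $e=A^{1/2}s/|A^{1/2}s|$ and $G=D\int ee^{\mathsf T}\dd\mu_A$. Let $H$ be symmetric and $h=\langle He,e\rangle$. Along the line $A_t=A^{1/2}(I+tH)A^{1/2}$ we have $p_{A_t}=p_A(1+th)$. Hence, at $t=0$,
\begin{equation}\label{F12}
F'=\frac{\tr\big((G-I)H\big)}{D},\qquad F''=\frac{\tr H^2}D-(1+\gamma)\int h^2\dd\mu_A+\gamma\Big(\int h\dd\mu_A\Big)^2 .
\end{equation}
In particular $|G-I|\le C|\nabla F|$. Here and below, constants are locally uniform in $A$. We use the directions
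$$H_i=D\int\tau_i^A\,ee^{\mathsf T}\dd\mu_A,\qquad Y_i(A)=A^{1/2}H_iA^{1/2},\qquad i=1,\dots,n+1 .$$
The $Y_i$ are smooth vector fields. Let $h_i=\langle H_ie,e\rangle$ and $\theta=\frac1D\sum_i\tr H_i^2$.

By the choice of the frame, $\tr H_i=0$. Therefore $\int h_i\dd\mu_A=\frac1D\tr(H_iG)=O(|G-I|)$. Next, $\sum_i\int h_i\tau_i^A\dd\mu_A=\theta$ and $|\tau^A|=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\sum_i\int h_i^2\dd\mu_A\ge\theta^2,\quad\text{with equality only if }h_i=\theta\tau_i^A\text{ for all }i .
\end{equation}
Let $\Pi$ be the projection onto $V_m$ in $L^2(p_A^{-1}\mu_A)$. In a suitable orthonormal basis, $\Pi\tau_i^A\Pi$ has the matrix $G^{-1/2}H_iG^{-1/2}$. Theorem \ref{variance} gives
$$\sum_i\|G^{-1/2}H_iG^{-1/2}\|_2^2=D-\sum_i\|(1-\Pi)\tau_i^A\Pi\|_2^2\ge\frac D{1+\gamma}.$$
Thus $\theta\ge(1+\gamma)^{-1}-C|G-I|$. Combining these facts with \eqref{F12}, we get
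\begin{equation}\label{super}
\sum_i\nabla^2F(Y_i,Y_i)\le\theta-(1+\gamma)\theta^2+C|G-I|^2\le C|\nabla F| .
\end{equation}
On $Z$ we have $G=I$, and the left side of \eqref{super} is nonnegative. So equality holds in \eqref{CS}, and $\theta=(1+\gamma)^{-1}$. In other words,
\begin{equation}\label{flow}
Y_i\,p_A=\theta\,\tau_i^A\,p_A\qquad\text{for }A\in Z,
\end{equation}
where the left side is the derivative of $A\mapsto p_A$ along $Y_i$.

\medskip\noindent\emph{Step 2: $Z$ is invariant under the flows of the $Y_i$.}
By \cite[Th\'eor\`eme 2.1]{Bony}, it suffices to prove the following. If an open Euclidean ball $B(A_1,R)$ is disjoint from $Z$ and has $A_0\in Z$ on its boundary, then $Y_i(A_0)\perp A_0-A_1$ for all $i$.

Suppose this fails. After shrinking the ball, we may assume that its closure meets $Z$ only at $A_0$. Let $\chi(A)=e^{-k|A-A_1|^2}-e^{-kR^2}$. On a small closed ball $N$ around $A_0$, and for large $k$,
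$$\sum_i\nabla^2\chi(Y_i,Y_i)>C|\nabla\chi|,$$
with $C$ as in \eqref{super}. For small $\varepsilon>0$, the values of $F-\varepsilon\chi$ on $\partial N$ exceed its value at $A_0$. So $F-\varepsilon\chi$ has a minimum in the interior of $N$. There $\nabla F=\varepsilon\nabla\chi$ and $\nabla^2F\ge\varepsilon\nabla^2\chi$, which contradicts \eqref{super}.

\medskip\noindent\emph{Step 3: the minimizers.}
For $A\in Z$, let $k(A)$ be the largest $k\in\{0,\dots,2m\}$ such that $p_A\in\ell_A^k\,V_{2m-k}$. This number is invariant under $\Gamma$. Choose $A\in Z$ for which $k=k(A)$ is minimal. Applying an element of $\Gamma$, we may assume $T_A=I$. Then $\ell_A=1$, and $p_A$ has degree exactly $2m-k$ on $\Sn$.

Fix $i$ and let $A(t)\in Z$ be the integral curve of $Y_i$ through $A$. For some $c\in\R^{n+1}$,
$$\ell_{A(t)}=1+t\,c\cdot x+O(t^2),\qquad\tau^{A(t)}x=x+t\big(c-(c\cdot x)x\big)+O(t^2).$$
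Since $k$ is minimal, $p_{A(t)}=\ell_{A(t)}^k\,r_t$ with $r_t\in V_{2m-k}$. The polynomial $r_t$ is smooth in $t$, because multiplication by $\ell_{A(t)}^k$ is an injective linear map depending smoothly on $t$. Differentiating at $t=0$ and using \eqref{flow}, we find
$$(\theta x_i-k\,c\cdot x)\,p_A=\dot r_0\in V_{2m-k}.$$
Multiplication by a nonzero linear form raises the exact degree on $\Sn$ by one, since $|x|^2$ is a prime in $\R[x]$. Hence $k\,c\cdot x=\theta x_i$. In particular $k\ge1$.

Now differentiate the identity $\int\tau_i^{A(t)}p_{A(t)}^{-\gamma}\dw=0$ at $t=0$. This gives
$$\frac\theta k\int(1-x_i^2)\dd\mu_A=\gamma\theta\int x_i^2\dd\mu_A .$$
Summing over $i$, we obtain $n/k=\gamma$, that is, $k=2m$.

As $k$ was minimal, every minimizer $A'$ has $p_{A'}=c\,\ell_{A'}^{2m}$. For our $A$, the function $p_A$ is constant and $\mu_A=\mathrm{d}w$. The condition $G=I$ then says that $A$ is a multiple of $I$. So $\min F=F(I)=0$, and the proposition is proved.
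\end{proof}

\section{proof of Theorem \ref{main}}

Theorem \ref{det} with $f=e^{(n+2m)u}$ gives $L_0(u)\le L_m(u)$. Letting $m\to\infty$, we obtain \eqref{first}. The statement on equality follows from conformal invariance. It remains to prove \eqref{second}, which we do in dual form.

For $0<a<1$ and a probability measure $\mu$, put $\bar\mu=\mu-\mathrm{d}w$ and
$$I_a(\mu)=-\frac12\iint\ln(1-a\,x\cdot y)\dd\bar\mu\dd\bar\mu=\frac12\sum_{j\ge1}\frac{a^j}j\iint(x\cdot y)^j\dd\bar\mu\dd\bar\mu .$$
Each kernel $(x\cdot y)^j$ is positive semidefinite. Hence $I_a$ is convex in $\mu$ and nondecreasing in $a$. It is also weakly continuous. Define
$$k_a(x,y)=\frac{1-a}{1-a\,x\cdot y},\qquad\eta_a(\mu)=\iint k_a\dd\mu\dd\mu,\qquad\delta_a=\int k_a(x,y)\dw(y).$$
Then $\delta_a\le\eta_a(\mu)\le1$, and $\delta_a\to0$ as $a\to1$. In terms of the variable $\varsigma=-\ln(1-a)$, direct computation gives
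\begin{equation}\label{Ia}
0\le I_a(\mu)\le\frac\varsigma2,\qquad\frac{\partial I_a(\mu)}{\partial\varsigma}=\frac{\eta_a(\mu)-\delta_a}{2a}.
\end{equation}
For $\alpha>1$ let
\begin{equation}\label{Theta}
\Theta(a,\alpha)=\max_\mu\Big(\frac1\alpha I_a(\mu)-\E^*(\mu)\Big)\ge0 .
\end{equation}
The maximum is attained by weak compactness. The function $\Theta$ is continuous, nondecreasing in $a$ and nonincreasing in $\alpha$. The next lemma says that a nontrivial maximizer must be concentrated.

\begin{lemma}\label{rigid}
Let $\mu$ be a maximizer in \eqref{Theta}. If $\eta_a(\mu)\le(\alpha-1)^2/(25n)$, then $\mu=\mathrm{d}w$, and so $\Theta(a,\alpha)=0$.
\end{lemma}

\begin{proof}
Let $u(x)=-\frac1\alpha\int\ln(1-a\,x\cdot y)\dd\mu(y)$. This function is real analytic. By the maximality of $\mu$ and the convexity of $I_a$,
$$\E^*(\mu')-\E^*(\mu)\ge\frac1\alpha\big(I_a(\mu')-I_a(\mu)\big)\ge\int u\dd(\mu'-\mu)$$
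for every probability measure $\mu'$. Thus $\mu\in\partial\E(u)$. By Theorem \ref{density}, $\mu=f\dw$ with $f\le(1+\Lambda u)_+^n$. Put $M=\|f\|_\infty\ge1$ and $\beta=|\int x\dd\mu|$.

We first bound $M$ in terms of $\beta$. The kernel
$$\pi_a(z,y)=\Big(\frac{\sqrt{1-a^2}}{1-a\,z\cdot y}\Big)^n$$
is symmetric, and for each $y$ it is the Jacobian of a M\"obius map. By \eqref{chord},
$$-\int\ln(1-x\cdot z)\,\pi_a(z,y)\dw(z)=-\ln(1-a\,x\cdot y)+\mathrm{const}.$$
So $\alpha u$ differs by a constant from the potential of $\nu=\int\pi_a(\cdot,y)\dd\mu(y)$. We have $\nu\le M$. Also $|\int z\,\nu\dw|\le\beta$, since $\int z\,\pi_a(z,y)\dw(z)=c_ay$ with $|c_a|\le1$. Lemma \ref{bathtub} now gives
$$M^{1/n}\le\max(1+\Lambda u)\le1-\frac1\alpha+\frac{1+\beta}\alpha M^{1/n}.$$
Equivalently,
\begin{equation}\label{Mbeta}
(\alpha-1)(1-M^{-1/n})\le\beta .
\end{equation}

Next we bound $\beta$. With $t=x\cdot y$ we have $\nabla x_i\cdot\nabla t=y_i-tx_i$. Symmetrizing in $x$ and $y$, we get
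$$\alpha\int\nabla x_i\cdot\nabla u\dd\mu=\iint x_i\frac{a(1-t)}{1-at}\dd\mu\dd\mu=\iint x_i(1-k_a)\dd\mu\dd\mu .$$
Let $K_a$ be the integral operator with kernel $k_a$. Then \eqref{KW} becomes
$$(\alpha-1)\int x\dd\mu=-\int x\,f\,K_af\dw=-\int x\,\big(f\,K_af-\delta_a\big)\dw .$$
The middle term has length at most $\eta_a(\mu)$. The last term has length at most
$$\int|f-1|\,K_af\dw+\int|K_a(f-1)|\dw\le\delta_a(M+1)\|f-1\|_{L^1}\le2\delta_a(M^2-1).$$
Together with \eqref{Mbeta} and $\delta_a\le\eta_a(\mu)$, the hypothesis yields
$$1-M^{-1/n}\le\frac1{25n}\min\{1,\,2(M^2-1)\}.$$
On $[1,2]$ the left side is at least $(M-1)/(4n)$. The first bound therefore gives $M<2$. The second then gives $\frac14(M-1)\le\frac6{25}(M-1)$. Hence $M=1$ and $f=1$.
\end{proof}

We claim that $\Theta\equiv0$. Let $\alpha_*$ be the infimum of those $\alpha>1$ for which $\Theta(a,\alpha)=0$ for all $a$. Since $\eta_a\le1$, Lemma \ref{rigid} shows that $\alpha_*$ is finite.

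Suppose that $\alpha_*>1$. By continuity, $\Theta(\cdot,\alpha_*)=0$. Choose $\alpha\in(1,\alpha_*)$ so close to $\alpha_*$ that
\begin{equation}\label{choice}
\frac1\alpha-\frac1{\alpha_*}<\frac{\eta_0}{2\alpha},\qquad\text{where }\eta_0=\frac{(\alpha-1)^2}{25n}.
\end{equation}
By \eqref{Ia},
\begin{equation}\label{upper}
\Theta(a,\alpha)\le\Big(\frac1\alpha-\frac1{\alpha_*}\Big)\frac\varsigma2 .
\end{equation}
On the other hand, for all $a$ near $1$ we have $\Theta(a,\alpha)>0$ and $\delta_a\le\eta_0/2$. For such $a$, every maximizer $\mu$ has $\eta_a(\mu)>\eta_0$, by Lemma \ref{rigid}. Use this $\mu$ as a competitor for larger values of $a$. By \eqref{Ia}, the lower right derivative of $\Theta$ with respect to $\varsigma$ is at least $\eta_0/(4\alpha)$. Hence
$$\Theta(a,\alpha)\ge\frac{\eta_0}{4\alpha}\,\varsigma-C .$$
As $\varsigma\to\infty$, this contradicts \eqref{choice} and \eqref{upper}. The claim is proved.

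Let $\mu_k$ be the component of $\mu$ in $\mathcal H_k$. Letting $\alpha\to1$ and then $a\to1$, and using Fatou's lemma, we obtain
\begin{equation}\label{dual}
\E^*(\mu)\ge\frac1{2n}\sum_{k\ge1}\frac{\|\mu_k\|_{L^2}^2}{\lambda_k}.
\end{equation}
For a polynomial $u=\sum u_k$, \eqref{fenchel} and \eqref{dual} give
$$\E(u)\le\int u\dw+\frac n2\sum_{k\ge1}\lambda_k\|u_k\|_{L^2}^2=\B(u).$$
A general $u\in C(\Sn)\cap H^{n/2}(\Sn)$ is the uniform limit of its convolutions with suitable nonnegative zonal polynomials of integral one. These convolutions do not increase $\B$. This proves \eqref{second}, and with it Theorem \ref{main}.\qed

\begin{remark}
By duality, \eqref{first} and \eqref{dual} say that every probability density $f$ satisfies
$$\frac1n\int f\ln f\dw\ge\E^*(f\dw)\ge-\frac12\iint\ln(1-x\cdot y)\,(f(x)-1)(f(y)-1)\dw\dw .$$
The two outer terms form the sharp logarithmic Hardy--Littlewood--Sobolev inequality \cite{Beckner,CL}. So the pluricomplex energy $\E^*$ refines that inequality as well.
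\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{dL},
$$L_m(u)=c+\int_0^1\!\!\int(u-c)\,b_m^{tu}\dw\dd t .$$
Theorem \ref{density} and \eqref{first} then give \eqref{explicit}.

Since $\int\Lambda u\dw=0$, the function $(1+t\Lambda u)^n$ has integral $1+O(t^2)$, and it is positive for small $t$. As $\int b_m^{tu}\dw=1$, Theorem \ref{density} implies
$$\limsup_{m\to\infty}\|b_m^{tu}-1-nt\Lambda u\|_{L^1}=O(t^2).$$
Integrating \eqref{dL} from $0$ to $\varepsilon$ gives \eqref{expansion}.
\end{proof}

\appendix
\section{proof of Lemma \ref{exist}}\label{appA}

In this appendix we show that $F$ is proper modulo scaling and $\Gamma$. We first prove an estimate on the complex quadric
$$Q=\{[\xi]\in\C P^{n+1}:\ \xi_0^2=\xi_1^2+\dots+\xi_{n+1}^2\}.$$
We then transfer it to the set $\Sn$ of real points by the following lemma, which is proved in Appendix \ref{appB}.

\begin{lemma}\label{sublevel}
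Given $n,d,D,K$ and $\varepsilon>0$, there is a constant $C$ with the following property. Let $S:\C^n\to\C^D$ be a polynomial map of degree at most $d$ with coefficients bounded by $K$. Then for $0<t\le1$,
$$\big|\{y\in[-1,1]^n:|S(y)|\le t\}\big|^2\le Ct^{-\varepsilon}\,\big|\{z\in\C^n:|z|\le C,\ |S(z)|\le Ct\}\big| .$$
\end{lemma}

We use some standard facts about $Q$. We have $-K_Q=\mathcal O(n)$ and $H^0(Q,\mathcal O(m))=V_m\otimes\C$. The identity component of the automorphism group of $Q$ is the image of the complexification $\Gamma_\C$. The compact form $U=\Gamma_\C\cap U(n+2)$ acts transitively on $Q$ and irreducibly on $V_m\otimes\C$. Let $\mathrm{d}V$ be the $U$-invariant probability measure on $Q$.

The $U$-invariant Hermitian product $\int_Qp\bar q\,|\xi|^{-2m}\dd V$ is real on $V_m$. In this appendix, $s$ denotes a real basis of $V_m$ which is orthonormal for this product. This change of basis alters $F$ only by a constant. We then have $|s|^2=D|\xi|^{2m}$ on $Q$.

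The Hermitian elements of the Lie algebra of $\Gamma_\C$ form the space $\mathfrak p\oplus i\,\mathfrak{so}(n+1)$, where $\mathfrak p$ consists of the infinitesimal boosts. In the basis $s$, the first summand acts by real symmetric traceless matrices, and we denote its image by $\mathfrak p_m$. The second summand acts by purely imaginary matrices. By Mostow's decomposition \cite{Mostow}, every positive definite $A$ can be written as $e^Ye^He^Y$, with $Y\in\mathfrak p_m$ and $H$ symmetric and orthogonal to $\mathfrak p_m$. It therefore suffices to prove that
\begin{equation}\label{proper}
F(e^H)\to+\infty\quad\text{as }\|H\|\to\infty,\qquad H\perp\mathfrak p_m,\quad\tr H=0 .
\end{equation}
Here $\|H\|$ is the operator norm.

\medskip\noindent\emph{Step 1: the complex integral.}
Let $H\neq0$ be as in \eqref{proper}. The weights $\phi_t=\frac nm\ln\langle e^{tH}s,s\rangle$ define smooth metrics on $-K_Q$, and $\phi_0$ is K\"ahler--Einstein. They are jointly plurisubharmonic when $t$ is regarded as the real part of a complex variable. For such a family, Berndtsson's theorem \cite{Berndtsson} states that
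$$\Phi_H(t)=-\ln\int_Qe^{-(\phi_t-\phi_0)}\dd V$$
is convex. Clearly $\Phi_H(0)=0$ and $\Phi_H'(0)=\frac n{mD}\tr H=0$. Plurisubharmonicity gives $\ddot\phi_0\ge|\bar\partial\dot\phi_0|^2$, so
$$\Phi_H''(0)=\int_Q\big(\ddot\phi_0-\dot\phi_0^2\big)\dd V\ge\int_Q\big(|\bar\partial\dot\phi_0|^2-\dot\phi_0^2\big)\dd V .$$
By the Lichnerowicz--Matsushima theorem \cite[Chapter 2]{Futaki}, the last integral is nonnegative. It vanishes only if $\dot\phi_0=\frac nm\langle Hs,s\rangle/|s|^2$ is the Hamiltonian of a holomorphic Killing field. These Hamiltonians are the functions of the same form with $H$ in the image of $\mathfrak p\oplus i\,\mathfrak{so}(n+1)$. Since $\langle Hs,s\rangle$ determines $H$, and $H$ is real, this would force $H\in\mathfrak p_m$.

Hence $\Phi_H''(0)>0$, and so $\Phi_H(1)>0$. By compactness, $\Phi_H(1)\ge\delta>0$ for all such $H$ with $\|H\|=1$. Convexity then gives
\begin{equation}\label{complex}
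\int_Q\Big(\frac{\langle e^Hs,s\rangle}{|s|^2}\Big)^{-n/m}\dd V\le e^{-\delta\|H\|},\qquad\|H\|\ge1 .
\end{equation}

\medskip\noindent\emph{Step 2: the real integral.}
Let $\lambda$ be the largest eigenvalue of $H$. Define $N>0$ on $Q$ by
$$N^2=e^{-\lambda}\frac{\langle e^Hs,s\rangle}{|s|^2},$$
so that $e^{-\|H\|}\le N\le1$. Consider the two charts $\xi=(1+\sum z_i^2,\,2z,\,\pm(1-\sum z_i^2))$, $z\in\C^n$. The images of $[-1,1]^n$ cover $\Sn$. On bounded subsets of the charts, $N$ is comparable to the length of $S=e^{(H-\lambda)/2}s$. This is a polynomial map with bounded degree and bounded coefficients.

Apply Lemma \ref{sublevel} with $\varepsilon=\delta/2$, followed by Chebyshev's inequality and \eqref{complex}. For $e^{-\|H\|}\le t\le1$ we obtain
$$w\{N\le t\}\le Ct^{-\delta/4}\,V\{N\le Ct\}^{1/2}\le C\,t^{n/m}\,e^{\gamma\lambda}\,e^{-\delta\|H\|/4}.$$
Summing over dyadic values of $t$ gives
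$$\int N^{-n/m}\dw\le C(1+\|H\|)\,e^{\gamma\lambda}e^{-\delta\|H\|/4}.$$
On $\Sn$ we have $p_{e^H}=2^me^\lambda N^2$. Therefore
$$\int p_{e^H}^{-\gamma}\dw\le C(1+\|H\|)e^{-\delta\|H\|/4}.$$
Since $\det e^H=1$, this proves \eqref{proper} and Lemma \ref{exist}.\qed

\section{proof of Lemma \ref{sublevel}}\label{appB}

Let $E=\{y\in[-1,1]^n:|S(y)|\le t\}$. We may assume $|E|>0$. Fix an integer $r\ge2$ with $2n/r\le\varepsilon$.

We use the Yomdin--Gromov lemma \cite{Gromov,Burguet}. It states that $E$ is the union of the images of at most $C$ maps $\varphi:(0,1)^k\to E$, $k\le n$, of class $C^r$, whose derivatives of orders $1,\dots,r$ are bounded by $1$. The number $C$ depends only on $n$, $r$ and the degree of the polynomials defining $E$. By the area formula, one of these maps has $k=n$ and satisfies $|\det\varphi'(a)|\ge c|E|$ at some point $a$.

Put $\rho=t^{1/r}/3$. Choose a cube of side $\rho$ in $(0,1)^n$ with a vertex at $a$. Let $\Psi$ be the Taylor polynomial of $\varphi$ of degree $r-1$ at $a$. On the cube, $|\Psi-\varphi|\le C\rho^r\le Ct$, and hence $|S\circ\Psi|\le Ct$.

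The degree of $S\circ\Psi$ is at most $dr$, and all norms on the space of such polynomials are equivalent. After rescaling, this shows that $|S\circ\Psi|\le Ct$ on the complex ball $B(a,\rho)\subset\C^n$. Thus
$$\Psi(B(a,\rho))\subset\{z:\ |z|\le C,\ |S(z)|\le Ct\}.$$

By B\'ezout's theorem, every point has at most $(r-1)^n$ regular preimages under $\Psi$. The function $|\det\Psi'|^2$ is subharmonic. Therefore
$$|\Psi(B(a,\rho))|\ge c\int_{B(a,\rho)}|\det\Psi'|^2\ge c\,\rho^{2n}|\det\varphi'(a)|^2\ge c\,t^{\varepsilon}|E|^2 .$$
This completes the proof.\qed

\end{document}
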